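# The Index of a Homogeneous Symplectomorphism Is Zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be closed manifolds of dimension at least three, and let $\chi:T^*Y\setminus0\to T^*X\setminus0$ be a homogeneous symplectomorphism. We prove that the scalar elliptic Fourier integral operators associated with $\chi$ have index zero. In particular, $\chi$ has a unitary quantization. More generally, all Pontryagin numbers of the manifold obtained by gluing the two coball bundles along $\chi$ vanish. The proof quantizes $\chi$ by a constructible sheaf and applies a signature theorem to its endomorphisms. We deduce that the index of Battisti, Coriasco and Schrohe on manifolds with boundary is zero as well.

## Introduction

We determine the index which A. Weinstein [W1] attached to a symplectomorphism $\chi:T^*Y\setminus0\to T^*X\setminus0$, positively homogeneous of degree one, for closed manifolds $X$ and $Y$ of dimension $n\ge3$. It is the Fredholm index of any scalar elliptic Fourier integral operator (FIO) associated with $\chi$. Our main result, Theorem 5.1, is that
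$$\operatorname{ind}\chi=0\qquad\text{for all }X,\ Y\text{ and }\chi .$$

The index is the obstruction to quantizing $\chi$ by a unitary operator. It also appears as a shift in the numbering of eigenvalues when $\chi$ intertwines two geodesic flows; see [W1, W2]. A topological formula for it was proved by C. Epstein and R. Melrose [EM] for $X=Y$, and by E. Leichtnam, R. Nest and B. Tsygan [LNT] in general. Epstein [Ep] extended it to other fillings. These formulas do not tell whether the index can be different from zero.

U. Battisti, S. Coriasco and E. Schrohe [BCS] defined the index on manifolds with boundary and noted the lack of nonzero examples, even in the closed case. Recently R. Deeley, M. Goffeng, A. Masters and E. Rezaei [DGMR] answered a question of Schrohe and Zelditch by constructing, through an h-principle, a contactomorphism of the $5$-torus with nonzero contact degree. For self-maps of a cosphere bundle $S^*X$, they record that the index vanishes when $\dim X$ is odd or equal to four, and they state the remaining dimensions as an open problem. We settle this problem, also for $X\ne Y$, as well as its analog for manifolds with boundary.

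The article proceeds as follows. In Section 1 the index formula reduces the problem to the vanishing of the Pontryagin numbers of $Z=B^*X\cup_\chi B^*Y$.

In Sections 2 and 3 we associate with $\chi$ a sheaf on $X\times Y$, apart from one case which is treated by topology. For $\chi$ isotopic to the identity, such a kernel is due to Guillermou, Kashiwara and Schapira [GKS]. We first construct it modulo local systems, using Guillermou's doubling [Gu] and wrapping as in Kuo [Ku]. The obstructions vanish because geodesics have nonnegative Morse index. This mechanism is familiar from Floer theory [CFO, La], and our local system $E$ is an analog of the Rabinowitz complex; cf. [GGV]. We then remove the ambiguity by tensoring with local systems and by studying the ends of the universal cover.

Section 4 contains a signature theorem for sheaves. It rests on Ranicki's algebraic boundary [Ra] and Borel's computation of the K-theory of $\mathbb Q$. In Section 5 we apply it to the kernel, following Thom's method of detecting the $L$-class by signatures. Section 6 treats manifolds with boundary. The results from sheaf theory that we use are stated in the Appendix.

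## 1. The Glued Manifold

Until Section 6, $X$ and $Y$ are closed and connected. Coefficients are in $k=\mathbb Q$. We identify the cosphere bundles by $\chi$, call the result $\Sigma$, and form the closed oriented $2n$-manifold
$$Z=B^*X\cup_\Sigma B^*Y .$$
The differential of $\chi$ glues $T(T^*X)$ and $T(T^*Y)$ to a complex vector bundle $\mathcal T_Z$, whose underlying real bundle is stably $TZ$. The pairs $(Z,X)$ and $(Z,Y)$ are $(n-1)$-connected, and $X,Y,\Sigma,Z$ have the same fundamental group $\pi_1$.

**Theorem 1.1** ([LNT]). *For $n\ge3$, one has $\operatorname{ind}\chi=\int_Z\hat A(Z)\,e^{c_1(\mathcal T_Z)/2}$.*

The rational class $c_1(\mathcal T_Z)$ is zero, since it vanishes on $Y$ and $H^2(Z)\to H^2(Y)$ is injective. Our task is therefore to prove the following.

**Theorem 1.2.** *For $n\ge3$, all Pontryagin numbers of $Z$ vanish.*

This is trivial for odd $n$. We may pass to finite covers. We may also replace $\chi$ by an analytic approximation, corrected by Gray's theorem. So we can make the following assumptions.

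**Assumptions.** The dimension $n\ge4$ is even, and $X$ and $Y$ are oriented. The manifolds, their metrics and $\chi$ are real analytic. The group $\pi_1$ is trivial, or infinite cyclic, or has one or infinitely many ends.

A tilde denotes the universal cover. We shall use the condition

(R) $\quad\pi_q(Z)\otimes\mathbb Q\ne0$ for some odd $q$ with $3\le q<n$.

**Lemma 1.3.** *Suppose that* (R) *fails.*

(a) *If $\pi_1=1$, then the algebra $H^*(Y)$ is generated by one element.*

(b) *If $\pi_1=\mathbb Z$, then the Pontryagin numbers of $Z$ vanish.*

*Proof.* Through degree $n$, the space $\tilde Z$ has the rational homology of a product of Eilenberg–MacLane spaces of even degrees.

(a) Through degree $n$, the algebra $H^*(Z)$ is polynomial. It agrees with $H^*(Y)$ below degree $n$, and $\dim H^n(Z)\le2$. If it has no generator of degree $<n$, we are done.

Otherwise let $a$ be a generator of least degree $d$. By duality there is no cohomology strictly between the degrees $n-d$ and $n$, so $d$ divides $n$. A second generator of degree $d$ would give three monomials of degree $n$. Hence $H^{n-d}(Y)$ is spanned by a power of $a$. If $b$ is another generator of degree $<n$, then $H^{d+|b|}(Y)\neq0$. By duality there is a monomial $c$ of degree $n-d-|b|$. Then $bc$ is a second monomial of degree $n-d$, a contradiction.

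(b) The homology of $\tilde Z$ is finitely generated over $k[t^{\pm1}]$. Suppose that $j\le n/2$ is the first degree in which it has infinite dimension. Then $\pi_j(\tilde Z)\otimes k$ has a free summand. Its symmetric square is a subquotient of $H_{2j}(\tilde Z)$ and is not finitely generated, which is impossible.

By duality over $k(t)$, the whole homology of $\tilde Y$ is thus finite-dimensional. Milnor's theorem [Mi] says that it then satisfies Poincaré duality in the odd dimension $n-1$. It vanishes in odd degrees below $n-1$, so $\tilde Y$ is a rational homology $(n-1)$-sphere. The same holds for $\tilde X$.

Consequently $H^j(Z)=0$ for $2\le j\le n-2$, and the signatures and Euler characteristics of $X$ and $Y$ vanish. If $4\mid n$, then $p_{n/4}(Z)$ vanishes on $Y$ by the signature theorem. It is thus a multiple of the Thom class of $X$, whose square is zero. Finally, $\operatorname{sign}Z=0$ by Novikov additivity, so the remaining number $p_{n/2}[Z]$ vanishes too. ∎

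## 2. Quantization Modulo Local Systems

We use the notation and the facts (A1)–(A5) of the Appendix. For $x\in\tilde X$ let
$$\Lambda_x=\chi^{-1}(S^*_x\tilde X)\subset S^*\tilde Y .$$
Let $\phi_t$ be the geodesic flow of $\tilde X$, transported to $S^*\tilde Y$. Let $H>0$ be its Hamiltonian and $T_t$ its quantization.

The sphere $\Lambda_x$ is $2$-connected, so it carries a simple microsheaf $\mathscr L_x$, unique up to shift. We choose the shifts to be constant under parallel transport in $x$. For fixed $x$, let $w_{a,b}$ be the doublings of $\mathscr L_x$.

**Lemma 2.1.** *Let $SS(G)$ be a compact analytic Legendrian with a component $\Lambda_{x'}$, along which $G$ is $\mathscr L_{x'}$. Let $0\le a<b$. Suppose that for $t\in[a,b]$ the sphere $\phi_t\Lambda_x$ meets $SS(G)$ only in $\Lambda_{x'}$, and not at all for $t=a,b$. Then $\operatorname{Hom}(w_{a,b},G)\in D^{\ge n-1}$.*

*Proof.* After a small isotopy of $G$, the point $x'$ is not conjugate to $x$. The intersections are then isolated points $p$. By Lemma 7.1 it suffices to show that
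$$\mu hom(T_t\mathscr L_x,\mathscr L_{x'})_p\in D^{\ge n-1}\qquad(t>0).$$

First let $\chi=\mathrm{id}$. For small $s>0$, the functor $T_s$ has the kernel $k_{\{\mathrm{dist}<s\}}[n]$ and preserves $D^{\le0}$. Hence $T_tk_x\in D^{\le-n}$ and $\operatorname{Hom}(T_tk_x,k_{x'})\in D^{\ge n}$ for all $t>0$. The claim follows from (7.2).

In general, the graph of the lift of $\chi$ is simply connected. We can therefore choose local quantized contact transformations over $\chi$ whose shifts agree on overlaps. They take $T_t\mathscr L_x$ at $p$ to $T_tk_x[c]$. The integer $c$ is locally constant in $(x,t,p)$, hence constant. As these transformations preserve $\mu hom$, we are reduced to the first case. ∎

Recall from (A1) that a sheaf is *reduced* if it has no nonzero morphisms to local systems.

**Proposition 2.2.** *There is a reduced sheaf $F_x$, unique up to isomorphism, with microsupport $\Lambda_x$ and microsheaf $\mathscr L_x$. It has the following properties.*

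(i) *If $G$ has microsupport $\Lambda_x$ and microsheaf $\mathscr L_x$, then the fiber of $\operatorname{Hom}(F_x,G)\to C^*(\Lambda_x)$ lies in $D^{\ge n-1}$.*

(ii) *$\operatorname{Hom}(F_x,F_{x'})\in D^{\ge n-1}$ for $x'\ne x$.*

(iii) *For small generic $\epsilon$ there is a triangle $w_{0,\epsilon}\to F_x\to T_\epsilon F_x$.*

*Proof.* Write $\Lambda^t=\phi_t\Lambda_x$. Choose a small $\epsilon$, less than the length of every geodesic loop at $x$, such that no multiple of $\epsilon$ is such a length. Put $w_j=w_{j\epsilon,(j+1)\epsilon}$.

We construct sheaves $W_1=w_0\to W_2\to\cdots$ with $W_{j+1}/W_j=w_j$. The sheaf $W_j$ will have microsupport $\Lambda^0\sqcup\Lambda^{j\epsilon}$, with microsheaves $\mathscr L_x$ and $T_{j\epsilon}\mathscr L_x[-1]$. Given $W_j$, split the interval of $w_j$ just after $j\epsilon$. Lemmas 7.1 and 2.1 show that the fiber of
$$\operatorname{Hom}(w_j[-1],W_j)\longrightarrow C^*(\Lambda^{j\epsilon})$$
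lies in $D^{\ge n-2}$. Since $n\ge4$, the unit lifts to a morphism. Its cone is $W_{j+1}$.

Let $F_x=\operatorname{colim}W_j$. It is reduced, because each $w_j$ is reduced by Lemma 7.1. To find its microsupport, interpolate by
$$W^t=\operatorname{cone}(w_{j\epsilon,t}[-1]\to W_j),\qquad j\epsilon<t<(j+1)\epsilon .$$
This family is microsupported in the movies of the fixed $\Lambda^0$ and the moving $\Lambda^t$. Let $0\le h\le H$ be a Hamiltonian with compact support disjoint from $\Lambda^0$. On the microsupport of the family $T^h_sW^t$, the covariables $\hat s,\hat t$ of $s,t$ satisfy $\hat t\le\hat s\le0$. Applying (A3) in the coordinates $(s+t,t)$ gives, for $0<s\le\epsilon/2$ and $t=(j+\frac14)\epsilon$, morphisms
$$W^t\to T^h_sW^t\to W^{t+s}\to T^h_sW^{t+s}.$$
Their consecutive composites are the structure maps. Hence $F_x\to T_s^hF_x$ is an isomorphism, and $h$ vanishes on $SS(F_x)$. This proves $SS(F_x)\subset\Lambda^0$.

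The same argument gives $SS(F_x/w_0)\subset\Lambda^\epsilon$. So $F_x$ has microsheaf $\mathscr L_x$, and $F_x/w_0$ has microsheaf $T_\epsilon\mathscr L_x$.

For $G$ as in (i), we have $\operatorname{Hom}(w_0,G)=C^*(\Lambda_x)$, while $\operatorname{Hom}(w_j,G)\in D^{\ge n-1}$ for $j\ge1$. This proves (i). In particular, there is a morphism $F_x\to G$ with locally constant cone. If $G$ is reduced, the cone is zero. Uniqueness and (iii) follow. For (ii), choose $\epsilon$ generic also with respect to the geodesics from $x$ to $x'$, and apply Lemma 2.1 to every $w_j$. ∎

By (A3), the $F_x$ form families over small balls in $\tilde X$. By (i), we have $\tau_{\le0}\operatorname{End}(F_x)=k$. The families therefore glue to a sheaf $\mathbf F$ on $\tilde X\times\tilde Y$, twisted by a class $\tilde\tau\in H^2(\tilde X;k^\times)$. It is simple along the graph of $\chi$. If $\tilde\tau\ne1$, then $\tilde\tau$ is nontrivial on $\pi_2(\tilde X)$, and there are no nonzero twisted local systems.

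Conjugating $\chi$ by the antipodal maps, we also obtain reduced sheaves $F'_x$ along $-\Lambda_x$ with microsheaves $D\mathscr L_x$. They form an oppositely twisted family $\mathbf F'$. Property (i) gives triangles
$$F_x\longrightarrow DF'_x\longrightarrow E_x ,\tag{2.1}$$
where the $E_x$ form a twisted local system $\mathbf E$ on $\tilde X\times\tilde Y$. Local systems have no nonzero morphisms to $DF'_x$. So $E_x[-1]\to F_x$ is the universal morphism from a local system to $F_x$.

For a sheaf $G$ on $\tilde Y$, let $\Psi(G)$ be the proper direct image of $\mathbf F'\otimes G$ to $\tilde X$. If $G$ is reduced, then
$$\Psi(G)_x^\vee=\operatorname{Hom}(G,DF'_x)=\operatorname{Hom}(G,F_x).\tag{2.2}$$
Let $J_x$ be the fiber of $k_x\to R_x[n]$ on $\tilde X$, where $R_x$ is to be read as $0$ if $\tilde\tau\ne1$.

**Lemma 2.3.** *We have $\Psi(F_x)\cong J_x$, and $\Psi:\operatorname{End}(F_x)\to\operatorname{End}(J_x)$ is an isomorphism. Moreover, $\Psi(T_\epsilon F_x)_x\in D^{\le-n}$.*

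*Proof.* Locally over $\tilde X$, the sheaf $\mathbf F'\otimes F_x$ is locally constant outside a compact subset of $\tilde Y$. The noncompact part contributes only a local system to the direct image. Thus $\Psi$ acts microlocally as a quantized contact transformation. It follows that $\Psi(F_x)$ is simple along $S^*_x\tilde X$, and that $\Psi(T_tF_x)=T_t\Psi(F_x)$ by (A3).

For a suitably twisted local system $\mathcal V$ on $\tilde X$, the proper direct image of $\mathbf F'\otimes\mathcal V$ to $\tilde Y$ is likewise locally constant. Interchanging the two direct images shows that $\Psi(F_x)$ is reduced.

The proof of Proposition 2.2 for $\chi=\mathrm{id}$ applies to twisted sheaves as well. So $\Psi(F_x)$ is a shift of $J_x$. The shift is zero, since $\operatorname{End}(F_x)=\Psi(F_x)_x^\vee$ starts in degree zero. The isomorphism (2.2) factors as
$$\operatorname{End}(F_x)\xrightarrow{\Psi}\operatorname{End}(J_x)\cong\operatorname{Hom}(J_x,k_x),$$
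which proves the second assertion.

Finally, $T_\epsilon J_x$ is the fiber of $k_{\{\mathrm{dist}(x,\cdot)<\epsilon\}}[n]\to R_x[n]$. Its stalk at $x$ lies in $D^{\le-n}$, because $\Omega\tilde X$ is connected. ∎

**Lemma 2.4.** *Let $\mathcal V$ be a local system on $\tilde Z$ with cohomology in degrees $2-n,\dots,0$, and let $\mathcal V_X,\mathcal V_Y$ be its restrictions. There are isomorphisms*
$$\mathbf F\otimes\mathcal V_X\cong\mathbf F\otimes\mathcal V_Y,\qquad\mathbf F'\otimes\mathcal V_X\cong\mathbf F'\otimes\mathcal V_Y,$$
*natural in $\mathcal V$. They induce the same pairing $\mathbf F\otimes\mathbf F'\otimes\mathcal V_X\to\omega_{\tilde Y}\otimes\mathcal V_Y$. If $\mathcal V$ has finite rank, then also $\mathbf E\otimes\mathcal V_X\cong\mathbf E\otimes\mathcal V_Y$, naturally in $\mathcal V$.*

*Proof.* The first two assertions hold for the underlying microsheaves, because $\mathcal V_X$ and $\mathcal V_Y$ agree on $\tilde\Sigma$.

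Let $G$ be $F_x\otimes\mathcal V_Y$ or $\mathcal Hom(F_x',\omega\otimes\mathcal V_Y)$. These two sheaves differ by a local system. The truncations of $\mathcal V$ filter $\operatorname{Hom}(T_\epsilon F_x,G)$ by the complexes
$$\operatorname{Hom}\big(\Psi(T_\epsilon F_x)_x,\,H^i(\mathcal V)[-i]\big),$$
which lie in $D^{\ge2}$ by Lemma 2.3. By Proposition 2.2(iii), for any complex $V\in D^{\le0}$, the space of morphisms $F_x\otimes V\to G$ is therefore equivalent to the space of morphisms of microsheaves. By (A3), the same holds in families over $\tilde X$.

So the microlocal morphisms and their relations lift. The cones of the lifted morphisms are fiberwise reduced and locally constant, hence zero. The last assertion follows from the universal property of $E_x$. ∎

Suppose now that (R) holds. Choose $0\ne\gamma\in\pi_q(\tilde Z)\otimes k$, and lifts $\gamma_X,\gamma_Y$ to $\tilde X,\tilde Y$. We regard them as primitive elements of the loop space homologies [MM]. Put
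$$\mathcal V=\tau_{\ge1-q}R_z\quad\text{on }\tilde Z .\tag{2.3}$$
Let $V$ be its stalk, and choose a functional $\ell$ on $H^{1-q}(V)$ with $\ell(\gamma)=1$.

Let $\mathcal W$ be a local system on $\tilde X$ or $\tilde Y$, and let $\rho:\mathcal W\to\mathcal W\otimes\mathcal V$ be a section of the map induced by the augmentation $\mathcal V\to k$. Since $\gamma$ is primitive and even, the operator $\nabla=(1\otimes\ell)\rho$ satisfies
$$\nabla\gamma-\gamma\nabla=1\tag{2.4}$$
on the stalk cohomology of $\mathcal W$.

**Lemma 2.5.** *Let a graded vector space carry operators $\gamma,\nabla$ of degrees $1-q$ and $q-1$ which satisfy (2.4). If it is bounded, it is zero. If it is finite-dimensional in each degree, its $\gamma$-power torsion is bounded below.*

*Proof.* The first claim follows from $[\nabla,\gamma^i]=i\gamma^{i-1}$. If $0\ne e\in\ker\gamma$, then $\nabla^ie$ is a nonzero eigenvector of $\gamma\nabla$ with eigenvalue $-i-1$. If $\ker\gamma$ were unbounded below, infinitely many eigenvalues would occur in one degree. So $\ker\gamma$ is bounded below, and then so is the torsion. ∎

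## 3. The Sheaf Kernel

The aim of this section is the following result.

**Theorem 3.1.** *If $\pi_1=\mathbb Z$, assume* (R). *There is a constructible sheaf $K$ on $X\times Y$, twisted by a class $\tau\in H^2(X;\{\pm1\})$, which is simple along the graph of $\chi$. Its restrictions $K_x$ to $\{x\}\times Y$ satisfy $\operatorname{End}(K_x)=k$.*

We often omit the index $x$ in (2.1).

**Lemma 3.2.** *The sheaves $F$ and $F'$ are bounded above. If $\pi_1=1$, their stalks are finite-dimensional in each degree.*

*Proof.* Locally, $F$ differs from a constructible sheaf by a constant complex, and its front is compact. So $\tau_{>j}F$ is locally constant for large $j$. It vanishes because $F$ is reduced.

Let $\pi_1=1$. In the quotient of vector spaces by finite-dimensional ones, the cohomology sheaves of $F$ are locally constant, hence constant. If $j$ were the largest degree with infinite-dimensional stalks, then $H^{j+n}(Y;F)$ would be nonzero. But $\Gamma(Y;F)=0$. The proof for $F'$ is the same. ∎

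Given a morphism of local systems $C\to E$, put $G=DF'\times_EC$. There are triangles
$$F\to G\to C,\qquad (E/C)[-1]\to G\to DF' .\tag{3.1}$$
We call $C$ *free* if $C=U\otimes R_y$ for a graded vector space $U$.

**Lemma 3.3.** *Suppose that $C$ is free, that $C\to E$ is injective on stalk cohomology, and that $G$ is constructible with compact support. Then $\operatorname{End}(G)=k$.*

*Proof.* By (7.3), (2.2) and Lemma 2.3,
$$\operatorname{Hom}(G,F)^\vee=\operatorname{Hom}(T_\epsilon F,G)[n]=\operatorname{Hom}(T_\epsilon F,F)[n]\in D^{\ge0}.$$
Hence $\operatorname{End}(G)\to\operatorname{Hom}(G,C)=\operatorname{End}(C)$ is surjective on $H^0$ and bijective in positive degrees.

The second triangle in (3.1) gives an exact sequence
$$H^0\operatorname{Hom}(C,(E/C)[-1])\to H^0\operatorname{End}(G)\to H^0\operatorname{End}(F)=k .$$
Its first term maps to zero in $H^0\operatorname{End}(C)$, by freeness and injectivity. So $\dim H^0\operatorname{End}(C)\le1$, which forces $\dim U\le1$. Therefore $\operatorname{End}(C)$ and $\operatorname{End}(G)$ lie in $D^{\le0}$.

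By (7.3), $\operatorname{Hom}(T_\epsilon G,G)\in D^{\ge n}$. Now (7.2) identifies $\operatorname{End}(G)$ with $\tau_{\le0}C^*(\Lambda_x)=k$. ∎

**Proposition 3.4.** *If $\pi_1=1$, there is a morphism $C\to E$ as in Lemma 3.3.*

*Proof.* Let $A=H_*(\Omega Y)$, and let $\mathcal H$ be the stalk cohomology of $E$. Both are finite-dimensional in each degree. It suffices to find a free $A$-submodule $A\otimes U\subset\mathcal H$ which is bounded above and whose quotient is bounded below. Indeed, it is induced by a morphism $U\otimes R_y\to E$, and (3.1) and Lemma 3.2 show that $G$ is constructible. If $\tilde\tau\ne1$, then $E=0$ and we take $U=0$. So let $\tilde\tau=1$.

*Step 1: the case $H^*(Y)=k[a]/(a^{r+1})$.* Here $A=k[\zeta]$ for $r=1$, and $A=\Lambda(\eta)\otimes k[\zeta]$ for $r\ge2$. The cone of $\zeta$ on $R_y$ has finite rank, and $\Gamma(Y;E)=0$. So $\zeta$ acts invertibly on $\mathcal H$.

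For $r\ge2$, apply Lemma 2.4 to the local system $\tau_{\ge1-|a|}R_z$, whose stalk has the basis $1,\eta$. We get an $A$-linear map $e\mapsto e\otimes1+e_1\otimes\eta$. If $\eta e=0$, it follows that $e=\pm\eta e_1$.

Thus in both cases $\mathcal H$ is free of finite rank over $A[\zeta^{-1}]$. A basis spans the required $U$.

From now on $H^*(Y)$ needs at least two generators. Then (R) holds by Lemma 1.3, and we use $\mathcal V$ from (2.3).

*Step 2: for $\mathcal W=\tau_{\ge-N}R_y$ and every $N$, the augmentation $F\otimes\mathcal W\to F$ has a section.* Lemma 2.4 gives an isomorphism $\iota:F\otimes V\to F\otimes\mathcal V_Y$. For $f:F\to F\otimes\mathcal W$ define $\partial f$ as the composite
$$F\xrightarrow{\ \otimes1\ }F\otimes V\cong F\otimes\mathcal V_Y\xrightarrow{\ f\ }F\otimes\mathcal W\otimes\mathcal V_Y\cong F\otimes\mathcal W\otimes V\xrightarrow{\ \ell\ }F\otimes\mathcal W[q-1].$$
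This operator is defined for every local system $\mathcal W$ and is natural in it. For $\mathcal W=k$ it kills the identity. We claim that it is injective on $H^{>0}\operatorname{End}(F)$.

By Lemmas 2.3 and 2.4, we may compute it on $\operatorname{End}(J_x)$, using $\Psi(\iota)$. The identity $k_x\otimes V=k_x\otimes\mathcal V_X$ gives a standard isomorphism $J_x\otimes V\cong J_x\otimes\mathcal V_X$. Moreover,
$$H^*\operatorname{End}(J_x)=H^*\operatorname{Hom}(J_x,k_x)=k\oplus H^{*-n+1}(\Omega X).$$
For degree reasons, $\Psi(\iota)$ differs from the standard isomorphism by an automorphism of $V$. In this step we absorb that automorphism into $\iota$.

On $R_x$, the standard isomorphism is $r\otimes v\mapsto\sum r'\otimes r''v$, where $\sum r'\otimes r''$ is the coproduct of $r$. Hence $\partial$ acts on $H^*(\Omega X)$ as multiplication by the class $r\mapsto\ell(r\cdot1)$. This class is even. It is indecomposable, since it is nonzero on the primitive element $\gamma_X$. As $H^*(\Omega X)$ is a free graded commutative algebra, the claim follows.

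The truncations of $\mathcal W$ give a spectral sequence of $H^*\operatorname{End}(F)$-modules
$$H^*\operatorname{End}(F)\otimes H^*(\mathcal W_y)\Longrightarrow H^*\operatorname{Hom}(F,F\otimes\mathcal W),$$
on which $\partial$ acts as $\partial\otimes1$. A first nonzero differential would take some $1\otimes w$ to a nonzero element of $H^{>0}\operatorname{End}(F)\otimes H^*(\mathcal W_y)$ killed by $\partial$. So the spectral sequence degenerates, and the section exists.

By the universal property of $E$, we obtain $A$-linear maps
$$\rho_N:\mathcal H\to\mathcal H\otimes A/A_{>N},\qquad\rho_N(e)=e\otimes1+\sum e_i\otimes a_i,\quad a_i\in A_{>0}.\tag{3.2}$$
Note that $A_{>0}$ lowers degrees in $\mathcal H$, so the $e_i$ have higher degree than $e$.

*Step 3: the torsion submodule.* The element $\gamma_X$ acts on $\mathcal H$ and commutes with $A$. By Lemma 2.4, both $\gamma_X$ and $\gamma_Y$ occur in relations (2.4). Let $\mathcal H_0$ be the $\gamma_X$-power torsion. By Lemma 2.5 it is an $A$-submodule which is bounded below. So it is a union of finite-dimensional submodules.

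Conversely, the union of all finite-dimensional $A$-submodules is $\gamma_Y$-power torsion, hence bounded below. It is stable under $\gamma_X$, and therefore equals $\mathcal H_0$.

It follows that $\bar{\mathcal H}=\mathcal H/\mathcal H_0$ has no nonzero finite-dimensional submodule. Neither has its iterated extension $\bar{\mathcal H}\otimes A/A_{>N}$. So $\rho_N$ descends to $\bar{\mathcal H}$.

*Step 4: $\bar{\mathcal H}$ is bounded above.* Suppose it is not. We first show that no homogeneous $a\ne0$ in $A$ annihilates $\bar{\mathcal H}^j$ for all large $j$. Take such an $a$ of least degree $N$; then $N>0$. Write its coproduct as
$$a\otimes1+\sum a'_\nu\otimes a''_\nu+\cdots,$$
where $a'_\nu\ne0$ and the $a''_\nu$ are independent and of the least positive degree that occurs. For $e$ of large degree, the equation $a\rho_N(e)=0$ and (3.2) give $a'_\nu e=0$. This contradicts the minimality of $N$.

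Now $\gamma_X$ is injective on $\bar{\mathcal H}$ and lowers degrees. So it is bijective in all large degrees. As it commutes with $A$, we get injections
$$A_N\hookrightarrow\bigoplus_{j_0\le j<j_0+q-1}\operatorname{Hom}(\bar{\mathcal H}^j,\bar{\mathcal H}^{j-N}),\qquad j_0\gg N .$$
Thus the Betti numbers of $\Omega Y$ are bounded. But $H^*(Y)$ needs two generators, so the minimal model of $Y$ has at least two odd generators [VS]. Then $H^*(\Omega Y)$ contains a polynomial ring in two variables, a contradiction.

*Step 5: $\bar{\mathcal H}$ is free.* This is the argument of Milnor and Moore [MM]. Let $U$ be a complement of $A_{>0}\bar{\mathcal H}$. By Step 4, the map $A\otimes U\to\bar{\mathcal H}$ is onto. Compose it with $\rho_N$ and project to $U\otimes A/A_{>N}$. The result sends $a\otimes e$ to $\pm e\otimes a$, plus terms whose first factor has higher degree. Taking $N$ large shows that $A\otimes U\to\bar{\mathcal H}$ is injective. Lifting $U$ to $\mathcal H$ gives the required submodule, with quotient $\mathcal H_0$. ∎

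**Proposition 3.5.** *Let $\pi_1$ be infinite, and assume* (R) *if $\pi_1=\mathbb Z$. There is an integer $j$, independent of $x$, such that $H^j(E)\neq0$ and $C=\tau_{\le j}E$ satisfies the hypotheses of Lemma 3.3.*

*Proof.* We identify the ends of $\tilde X$ and $\tilde Y$ through $\tilde\Sigma$. The sheaves $F$ and $DF'$ are locally constant outside a compact set. At an end $e$, let $\alpha(e)\ge-\infty$ be the highest degree of the stalk of $F$, and let $\beta(e)\le\infty$ be the lowest degree of the stalk of $DF'$. These functions are locally constant in $e$ and independent of $x$.

*Step 1: if a minimizing geodesic line $c:\mathbb R\to\tilde X$ runs from $e_-$ to $e_+$, then*
$$\alpha(e_-)+n-2\le\beta(e_+).\tag{3.3}$$
Let $N_\pm$ be the union of the fronts of $\Lambda_{c(s)}$ for $\pm s\ge s_0$. If the fronts of $\Lambda_x$ and $\Lambda_{x'}$ meet, then $\operatorname{dist}(x,x')$ is bounded, by cocompactness. So the closed sets $N_\pm$ are disjoint for large $s_0$.

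On each compact subset of $\tilde Y$, the family $F_{c(s)}$ is constant for large $s$. Its limit as $s\to\infty$ is a local system $I$. Put $F_0=F_{c(s_0)}$, and let $F_1$ be the direct image to $\tilde Y$ of the family over $[s_0,\infty)$. There are morphisms
$$F_0\leftarrow F_1\to I$$
which are isomorphisms outside $N_+$. The fiber of the second is the proper direct image of the family, which is reduced. In the same way, define $F_0'\leftarrow F_1'\to I'$ from $F'_{c(s)}$ for $s\le-s_0$.

Write $\langle G,G'\rangle=\Gamma_c(G\otimes G')$. Near $N_+$, both $F_0'$ and $F_1'$ agree with $I'$. Hence $\langle F_1,F_i'\rangle=\langle I,F_i'\rangle$ for $i=0,1$. Together with the symmetric statement, this gives
$$\langle F_1,F_0'\rangle=0,\qquad\langle F_0,F_1'\rangle=0,\qquad\langle F_1,F_1'\rangle=\langle I,I'\rangle .$$
The fibers of $F_1\to F_0$ and $F_1'\to F_0'$ have disjoint supports. So the square of the four tensor products is a pushout, and
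$$\langle I,I'\rangle[1]\cong\langle F_0,F_0'\rangle\in D^{\le1-n}$$
by (2.2) and Proposition 2.2(ii). The top degrees of $I$ and $I'$ are $\alpha(e_-)$ and $-\beta(e_+)-n$. By (A1), that of $\langle I,I'\rangle$ is $\alpha(e_-)-\beta(e_+)$. This proves (3.3).

*Step 2: (3.3) holds for all pairs of ends.* A line exists, and any two distinct ends are joined by one. This settles the case of one end. If there are infinitely many ends, none is isolated, and the local constancy of $\alpha$ and $\beta$ gives the claim.

There remains the case $\pi_1=\mathbb Z$ and $e_-=e_+=e$. Letting $x$ tend to the other end $e'$, we extend both $F$ and $F'$ from a neighborhood of $e$ to local systems on $\tilde Y$. The pairing and the isomorphisms of Lemma 2.4 pass to this limit. So the stalk cohomology of $F$ at $e$ carries operators $\gamma_Y,\nabla$ satisfying (2.4), and both have adjoints for the pairing with $F'$. They therefore act on the image of $H^*(F)\to H^*(DF')$ at $e$. This image is bounded, hence zero by Lemma 2.5.

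Suppose that $\alpha(e)+n-2>\beta(e)$. Then $\alpha(e)$ is finite, and (2.1) at $e$ gives $H^{\alpha(e)-1}(E)\ne0$. On the other hand, Step 1 gives $\alpha(e')<\alpha(e)<\beta(e')$. So (2.1) at $e'$ gives $H^{\alpha(e)-1}(E)=0$, a contradiction.

*Step 3.* Choose $j$ with $\alpha-1\le j\le\beta-n+1$ at all ends. By (2.1), the morphism $C=\tau_{\le j}E\to F[1]$ is an isomorphism outside a compact set, and $E/C\in D^{\ge j+n-1}$. So $G$ has compact support. Being simple along $\Lambda_x$ and zero somewhere, it is constructible. By (3.1),
$$\Gamma_c(C)=\Gamma_c(G)=\Gamma(G)=\Gamma(E/C)[-1].$$
This complex lies in both $D^{\le j+n}$ and $D^{\ge j+n}$. Hence $H^j(C_y)\otimes R_y\to C$ is an isomorphism on $\Gamma_c$. It is then an isomorphism by (A1), so $C$ is free.

If $C=0$, then $\Gamma(G)=0$. By Kashiwara's index theorem [KS, §9.5], the characteristic cycle of $G$ would have intersection number zero with the zero section. By the Thom isomorphism, its boundary $\Lambda_x$ would be null-homologous in $\tilde\Sigma$. But the fiber of $\tilde\Sigma\to\tilde X$ is not null-homologous, because $H_n(\tilde X)=0$. ∎

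*Proof of Theorem 3.1.* If $\pi_1=1$, let $K_x$ be the sheaves obtained from the sheaf $G$ of Proposition 3.4 by parallel transport.

If $\pi_1$ is infinite, let $G_x$ be the sheaves of Proposition 3.5. They are preserved by parallel transport. A deck transformation $g$ takes $F_x$ to a shift of $F_{gx}$. The shift is zero, since both sheaves have top degree $j+1$ at infinity. Thus $gG_x\cong G_{gx}$. By (A3), $\operatorname{Hom}(G_x,G_{x'})$ is independent of $x'\neq x$. It vanishes, because the supports are disjoint for suitable $x'=gx$. The direct image $K_x$ of $G_x$ to $Y$ therefore depends only on the image of $x$ in $X$, and
$$\operatorname{End}(K_x)=\bigoplus_g\operatorname{Hom}(G_x,G_{gx})=k .$$

In both cases, the local families glue to a sheaf $K$ twisted by a class in $H^2(X;k^\times)=H^2(\Sigma;k^\times)$. Up to inversion, this is the obstruction class of (A2) for the graph of $\chi$. So it has coefficients in $\{\pm1\}$. ∎

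## 4. A Signature Theorem for Simple Sheaves

For a complex vector bundle $\mathcal T$, put $\mathcal P(\mathcal T)=L(\mathcal T_{\mathbb R})^{1/2}$, where $L$ is Hirzebruch's class. This class is multiplicative and invariant under conjugation. For a real bundle $V$, we have $\mathcal P(V\otimes\mathbb C)=L(V)$.

Let $M$ be a closed oriented manifold of dimension $m\equiv0\bmod4$. Let $F$ be a constructible sheaf, simple along an analytic Legendrian $\Lambda$. The part of its characteristic cycle in $B^*M$ is an $m$-chain $CC(F)$ with boundary $\Lambda$, which is thereby oriented. Off the front, its multiplicity along the zero section is the Euler characteristic of the stalk.

Suppose that $\Lambda$ bounds a compact oriented manifold $B$. The cone over $\Lambda$ is Lagrangian, so $T(T^*M)$ and $TB\otimes\mathbb C$ glue to a bundle $\mathcal T$ on $B^*M\cup_\Lambda B$. Define
$$z=CC(F)-[B],\qquad\sigma(F)=\operatorname{sign}B+\langle\mathcal P(\mathcal T),z\rangle .$$
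By the signature theorem and Novikov additivity, $\sigma(F)$ is independent of $B$. It is invariant under isotopies and additive for direct sums with disjoint microsupports. Also $\sigma(D'F)=\sigma(F)$, since duality acts on $CC$ by the antipodal map, which conjugates $\mathcal T$.

**Theorem 4.1.** *Suppose that $M$ and $\Lambda$ are connected, and that every rank one local system on $\Lambda$ is pulled back from $M$. If $H^{m/2}\operatorname{End}(F)=0$, then $\sigma(F)=0$.*

We first prove a statement in dimension $m+1$. Let $N$ be a closed oriented $(m+1)$-manifold. Let $\mathscr L$ be a microsheaf on $S^*N$ which, locally on $N$, is represented by constructible sheaves $F_i$. Their Euler characteristic functions differ by constants and define a class $e(\mathscr L)\in H^1(N;\mathbb Z)$. By (7.1), the complex $\mathcal S=\pi_*\mu hom(\mathscr L,\mathscr L)$ is locally the cone of
$$F_i\otimes D'F_i\longrightarrow\mathcal Hom(F_i,F_i)=D'(F_i\otimes D'F_i).$$
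It is thus the algebraic boundary, in the sense of [Ra], of the symmetric form $\operatorname{tr}(ab)$ on $F_i\otimes D'F_i$.

**Proposition 4.2.** *These local boundaries glue to a self-duality $\mathcal S\cong D'\mathcal S[1]$. If $e(\mathscr L)=0$, the resulting form on $H^{m/2}(N;\mathcal S)$ has signature zero.*

*Proof.* We use connective K-theory $\mathbb K$ and the symmetric L-theory spectrum $\mathbb L$ of stable ∞-categories with duality. By [CD], the functor $\mathbb L$ takes Verdier sequences of categories with duality to fiber sequences. It is unchanged by reduction along an isotropic subcategory.

*Step 1: a map from K-theory to L-theory.* For a small idempotent complete stable ∞-category $\mathcal C$, let $\mathsf N\mathcal C=\mathcal C\otimes\mathcal C^{\rm op}$, with the duality that interchanges the factors. If $\mathcal C$ has a semiorthogonal decomposition into $\mathcal A$ and $\mathcal B$, then one of the two mixed tensor products is isotropic, with reduction $\mathsf N\mathcal A\times\mathsf N\mathcal B$. Thus $\mathbb L\mathsf N$ is an additive invariant. It also preserves filtered colimits.

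Natural transformations from $\mathbb K$ to such an invariant are classified by its value on finite spectra [BGT, Theorem 10.3]. The unit form therefore gives a natural map $\mathbb K\to\mathbb L\mathsf N$. It sends an object $x$ to the self-dual object $x\otimes x$.

*Step 2: local categories.* Choose a triangulation of $N$ adapted to the $F_i$, such that each open star lies in the domain of some $F_i$. For a simplex $s$, let $\mathcal C_s$ be the category of sheaves on its open star which are constructible for the triangulation, with duality $D'$. The constant sheaves form a copy of $\operatorname{Perf}(k)$ in $\mathcal C_s$, and its inclusion has both adjoints. Let $\mathcal Q_s$ be the quotient.

The morphism complexes of $\mathcal Q_s$ are the cones of
$$\operatorname{Hom}(G,k)\otimes\operatorname{Hom}(k,G')\to\operatorname{Hom}(G,G').$$
Sections over a star are stalks at its center. So (7.1) shows that $\mathcal Q_s$ embeds fully faithfully in microsheaves. Hence $\mathscr L$ defines an object of $\lim_s\mathcal Q_s$.

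The functor $\mathsf N\mathcal C_s\to\mathcal C_s$, $(G',G)\mapsto G'\otimes D'G$, takes symmetric forms to symmetric forms by evaluation. The algebraic Thom construction [CD, I, §§2.4, 7.3] extends it, naturally in $s$, to a duality preserving functor into the arrow category:
$$(G',G)\longmapsto\big(G'\otimes D'G\to\mathcal Hom(G,G')\big).$$
This arrow is invertible if $G$ or $G'$ is constant. We obtain a diagram
$$\begin{array}{ccccc}\mathsf N\operatorname{Perf}(k)&\to&\mathsf N\mathcal C_s&\to&\mathsf N\mathcal Q_s\\ \downarrow&&\downarrow&&\downarrow\\ \mathcal C_s&\to&\operatorname{Ar}(\mathcal C_s)&\xrightarrow{\rm cone}&\mathcal C_s^{[1]},\end{array}$$
where $\mathcal C_s^{[1]}$ has the duality $D'[1]$. The image of $\mathscr L\otimes\mathscr L$ is $\mathcal S$. This proves the first assertion.

*Step 3: the Witt class of $\mathcal S$.* The bottom row is the metabolic Verdier sequence, and $\mathbb L(\operatorname{Ar}\mathcal C_s)=0$. The spectrum $\mathbb K(\mathcal Q_s)$ is the cofiber of $\mathbb K(k)\to\mathbb K(\mathcal C_s)$. Hence the map of Step 1, followed by the right vertical arrow, factors naturally as
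$$\mathbb K(\mathcal Q_s)\to\mathbb K(k)[1]\to\mathbb L(k)[1]\to\mathbb L(\mathcal C_s^{[1]}).$$
The middle map does not depend on $s$.

Now take the limit over $s$. Restriction to an open union of simplices is a Verdier quotient by the sheaves supported on the complement. So $\mathbb L$ satisfies Mayer–Vietoris for such unions, and the last limit is the L-spectrum of the sheaves on $N$ constructible for the triangulation. The Witt class of $\mathcal S$ thus comes from a class in $\mathbb K(k)^1(N)$ whose image in $H^1(N;K_0(k))$ is $e(\mathscr L)$. If this image vanishes, the class lifts to $\tau_{\ge1}\mathbb K(k)$.

For $i>0$, the group $K_i(\mathbb Q)$ is torsion unless $i\equiv1\bmod4$, by Borel's theorem [Bo] and Quillen's localization sequence. The group $L_i(\mathbb Q)$ is zero unless $4\mid i$. So $\tau_{\ge1}\mathbb K(k)\to\mathbb L(k)$ is rationally null. The Witt class of $\mathcal S$ is therefore torsion, and its signature is zero. ∎

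**Lemma 4.3.** *In the situation of Theorem 4.1, there are a compact oriented manifold $N$, whose boundary consists of copies of $\pm M$, a sheaf $G$ on $\partial N$, and a compact connected oriented Legendrian $\hat\Lambda\subset S^*N$, with the following properties.*

(a) *On each boundary component, $G$ is a direct sum of isotopic copies of $F$ and $D'F$ with disjoint microsupports. Over a collar, $\hat\Lambda$ is the product of $SS(G)$ and an interval.*

(b) *The Legendrian $\hat\Lambda$ carries a simple microsheaf.*

(c) *The Euler characteristic function of $G$ extends to an integer valued function on $N$, defined off the front, whose jumps form the chain $\pi_*[\hat\Lambda]$.*

(d) *$\operatorname{sign}\hat\Lambda=c\,\sigma(F)$ for an integer $c\ne0$.*

*Proof.* Let $\mathcal B$ be the $2$-connected cover of $U/O$. It carries an oriented virtual bundle $\nu$ of rank zero with trivialized complexification. Its rational cohomology is an exterior algebra on classes of degrees $5,9,13,\dots$, on which complex conjugation acts by $-1$.

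Let $\mathbf T$ be the Thom spectrum of $\nu\oplus\mathbb R$. Let $\mathcal X$ be the homotopy fiber of the Thom class $\Omega^\infty\mathbf T\to K(\mathbb Z,1)$. By the Pontryagin–Thom construction, a map from $M$ to $\mathcal X$ is represented by the following data:

- a map $\pi:\Lambda\to M$ of codimension one;
- a map $\Lambda\to\mathcal B$ identifying $\nu$ with $\pi^*TM-T\Lambda-\mathbb R$;
- an integer valued function whose jumps form $\pi_*[\Lambda]$.

The algebra $H^*(\mathcal X)$ is generated by classes $\kappa_a$, for $a\in H^{>0}(\mathcal B)$, which pull back to $\pi_!a$.

By (A2), the Gauss map of $\Lambda$ lifts to $\mathcal B$. We choose a lift inducing the given orientation. With its Euler characteristic function, $F$ then defines a map to $\mathcal X$. So does $D'F$, with the conjugate lift.

Let $G_r$ be the sum of $r$ generically perturbed copies of $F\oplus D'F$. The characteristic numbers
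$$\langle p_I(M)\,\kappa_{a_1}\cdots\kappa_{a_l},[M]\rangle$$
of $[M,G_r]\in\Omega^{SO}_m(\mathcal X)$ are homogeneous of degree $l\le m$ in $r$. They vanish for $l=1$: then $a_1$ has odd degree, and the contributions of $F$ and $D'F$ cancel.

Choose integers $c_0,\dots,c_m$ such that $\sum_rc_rr^l$ is zero for $l=0,2,3,\dots,m$ and nonzero for $l=1$. After multiplying them by a common integer, we have $\sum c_r[M,G_r]=0$. A null-bordism provides $N$, the sheaf $G$, a map $\hat\Lambda\to N$ with its map to $\mathcal B$, and the function in (c). By $0$-surgeries we make $N$ and $\hat\Lambda$ connected.

Since $\dim\hat\Lambda=m$, the map to $N$ lifts to $S^*N$, relative to the collar. For the same reason, the trivialization of $\nu\otimes\mathbb C$ destabilizes to an isomorphism of $T\hat\Lambda\otimes\mathbb C$ with the contact bundle. This is a formal Legendrian immersion. The relative $C^0$-dense h-principle [ElM, §16.1] deforms it to a Legendrian immersion, which is generically an embedding. Then (a) and (c) hold, and (b) follows from (A2).

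Finally, $\sigma(G)=2\sum_rc_rr\,\sigma(F)$. We can also compute $\sigma(G)$ with $B=\hat\Lambda$. In that case $\mathcal T$ is stably pulled back from $N$, and $z$ bounds in $N$ by (c). So $\sigma(G)=\operatorname{sign}\hat\Lambda$. ∎

*Proof of Theorem 4.1.* By approximation and general position, we may take $\hat\Lambda$ subanalytic and of a high differentiability class, with $\pi:\hat\Lambda\to N$ finite and generically injective.

Choose a simple microsheaf on $\hat\Lambda$. As $\hat\Lambda$ is connected, we may shift it so that its characteristic cycle gives the chosen orientation. On each boundary component of $\hat\Lambda$, it differs from the corresponding summand $F_i$ of $G$ by an even shift and a rank one local system. By hypothesis, we can absorb these into $F_i$. This changes neither its endomorphisms nor its Euler characteristic function.

Let $N^+$ be the double of $N$, with a collar $O=\partial N\times(-\epsilon,\epsilon)$ whose positive half lies in $N$. Extend the microsheaf to $N^+$ by $G\boxtimes k_{[0,\epsilon)}$ on $O$, and by zero outside $N$. The result $\mathscr L$ has $e(\mathscr L)=0$ by (c). So $\mathcal S$ has signature zero.

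We compute this signature by Novikov additivity, cutting along $\partial N\times\{\epsilon/2\}$, where $\mathcal S$ is a product. The outer part contributes the signature of the form on $H_c^{m/2}(O;\mathcal S)$. On $O$, the complex $\mathcal S$ is the cone of
$$(G\otimes D'G)\boxtimes k_{(0,\epsilon)}\to\mathcal Hom(G,G)\boxtimes k_{[0,\epsilon)} .$$
Therefore
$$H_c^{m/2}(O;\mathcal S)=\bigoplus_{i,j}H^{m/2}(\partial N;F_i\otimes D'F_j).$$
The diagonal terms are dual to $H^{m/2}\operatorname{End}(F_i)=0$. The form pairs the term $(i,j)$ only with the term $(j,i)$. Its signature is thus zero.

Over the interior of $N$, we have $\mathcal S=\pi_*k_{\hat\Lambda}$. An endomorphism of this sheaf is determined by the image of the unit section, as $\pi$ is finite and generically injective. So it is a scalar, and our self-duality is a multiple of Poincaré duality. The inner part therefore contributes $\pm\operatorname{sign}\hat\Lambda$. We conclude that $\operatorname{sign}\hat\Lambda=0$, and (d) gives $\sigma(F)=0$. ∎

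## 5. The Index on Closed Manifolds

*Proof of Theorem 1.2.* By Lemma 1.3(b), we may assume that the kernel $K$ of Theorem 3.1 exists.

*Step 1: a multiplicative splitting.* There is a commutative diagram of differential graded algebras in which $C^*(X)$ and $C^*(Y)$ map to $C^*(\Sigma)$ through
$$\operatorname{End}(K)\longrightarrow\Gamma\mu hom(K,K)=C^*(\Sigma).$$
By (A3) and Theorem 3.1, the direct image of $\mathcal Hom(K,K)$ to $X$ is $k_X$. So $C^*(X)\to\operatorname{End}(K)$ is a quasi-isomorphism. Taking homotopy fiber products gives
$$C^*(Y)\simeq C^*(X)\times_{\operatorname{End}(K)}C^*(Y)\longrightarrow C^*(X)\times_{C^*(\Sigma)}C^*(Y)\simeq C^*(Z).$$
We obtain a ring homomorphism $s:H^*(Y)\to H^*(Z)$ which splits the restriction. Let $\theta$ be the Thom class of $X\subset Z$. Then $H^*(Z)=s(H^*(Y))\oplus\theta H^*(X)$, and
$$\mathcal P(\mathcal T_Z)=s(L(Y))+\theta\lambda\tag{5.1}$$
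for some $\lambda\in H^*(X)$. We shall prove that $\lambda=0$. Its components have degrees $p$ with $4\mid p+n$.

*Step 2: testing $\lambda$ in degrees $p<n$.* The homotopy fiber of $\tau:X\to K(\{\pm1\},2)$ has the rational homology of $X$, and framed bordism is rationally homology. So $H_p(X)$ is spanned by analytic maps $f:P\to X$, where $P$ is closed, connected and stably parallelizable, and $f^*\tau=1$.

The pullback $K_P$ of $K$ to $P\times Y$ is an untwisted sheaf. It is simple along $\Lambda=P\times_X\Sigma$, which is connected and has the fundamental group of $P$. Furthermore $\operatorname{End}(K_P)=C^*(P)$, which has no cohomology in degree $(p+n)/2>p$. Theorem 4.1 gives $\sigma(K_P)=0$.

We compute $\sigma(K_P)$ with $B=f^*B^*X$. This manifold has no homology in the middle degree, so its signature is zero. There is a natural map
$$g:(P\times Y)\cup_\Lambda B\longrightarrow Y\cup_\Sigma B^*X\simeq Z .$$
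The tangent planes to the cone over $\Lambda$ project onto $TP$. The symplectic rescaling $(v,\xi)\mapsto(v/t,t\xi)$ of $TP\oplus T^*P$, with $t\to0$, deforms them to $TP\oplus d\chi^{-1}(T_x^*X)$. Hence $\mathcal T\cong(TP\otimes\mathbb C)\oplus g^*\mathcal T_Z$. As $L(P)=1$, formula (5.1) yields
$$0=\sigma(K_P)=\langle g^*s(L(Y)),z\rangle\pm\langle f^*\lambda,[P]\rangle .\tag{5.2}$$
For $p>0$ the first term vanishes, since $z$ has degree $p+n>n$. Thus $\lambda$ vanishes in the degrees $0<p<n$.

*Step 3: degree zero.* Let $P=\{x\}$ and $F=K_x$. We show that the first term of (5.2) vanishes here too. Having perturbed $\chi$ at the outset, we may assume that $\pi:\Lambda\to Y$ is finite and generically injective.

Let $\mathcal I$ be the fiber of $k_Y\to\pi_*k_\Lambda$, so that $H^n(Y;\mathcal I)=H^n(Y\cup_\Lambda B)$. By (7.1), the unit $k_Y\to\mathcal Hom(F,F)$ induces a morphism $\mathcal I\to D'F\otimes F$. Consider the functional
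$$H^n(Y;\mathcal I)\to H^n(Y;D'F\otimes F)\xrightarrow{\ \rm tr\ }H^n(Y)=k .\tag{5.3}$$
Off the front, the trace of the unit is the Euler characteristic of the stalk. So (5.3) agrees with evaluation on $z$ for classes supported off the front. These classes span $H^n(Y;\mathcal I)$, because the restriction of $\mathcal I$ to the front is concentrated in degree one and supported in dimension at most $n-2$.

By the construction of $s$, the classes $g^*s(b)$ with $b\in H^n(Y)$ come from the fiber of $C^*(Y)\to\operatorname{End}(F)$. They are therefore killed by the first map in (5.3). Hence $\lambda$ vanishes in degree zero.

*Step 4: degree $n$.* The space $H^n(Z)$ has dimension two and contains the isotropic line $s(H^n(Y))$. So
$$0=\operatorname{sign}Z=\langle\mathcal P(\mathcal T_Z)^2,[Z]\rangle=2\langle\theta\lambda,[Z]\rangle .$$
This proves $\lambda=0$, and so $L(Z)=s(L(Y)^2)$. The components of $L(Z)$ generate the ring of rational Pontryagin classes. That ring thus lies in the image of $s$, which is zero in degree $2n$. ∎

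Theorems 1.1 and 1.2 now give the main result.

**Theorem 5.1.** *Let $X$ and $Y$ be closed manifolds of dimension $n\ge3$. Let $\chi:T^*Y\setminus0\to T^*X\setminus0$ be a symplectomorphism, positively homogeneous of degree one. Then every scalar elliptic FIO associated with $\chi$ has index zero.*

**Corollary 5.2.** *Every such $\chi$ is the canonical transformation of a unitary FIO $L^2(Y)\to L^2(X)$. In particular, $\chi$ is induced by an order-preserving isomorphism between the algebras of classical pseudodifferential operators.*

*Proof.* Take an elliptic FIO $\Phi$ of order zero. As its index is zero, it becomes invertible after adding a smoothing operator of finite rank. Then $\Phi(\Phi^*\Phi)^{-1/2}$ is a unitary FIO, and conjugation by it is the required isomorphism. ∎

The second statement is a converse to the theorem of Duistermaat and Singer [DS]. Theorem 5.1 also shows that no shift of the numbering occurs in Weinstein's comparison of eigenvalues [W1].

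## 6. The Index on Manifolds with Boundary

Let $X$ and $Y$ now be compact manifolds with boundary. Following [BCS], a homogeneous symplectomorphism $\chi$ is *admissible* if it preserves the boundary and its components satisfy the transmission condition. It then induces the lift of a diffeomorphism $b:\partial Y\to\partial X$.

Let $\mathcal U=r^+U^\chi e^+$ be the truncation of a FIO whose principal symbol $u$ is a unitary section of the Maslov bundle. By [BCS, §6], the operator $\mathcal U$ is elliptic, and for $n\ge3$ its index $\operatorname{ind}\chi$ does not depend on $u$.

**Theorem 6.1.** *If $n\ge3$, then $\operatorname{ind}\chi=0$ for every admissible symplectomorphism $\chi$.*

*Proof.* Identify collars of the boundaries by means of $b$. Near the boundary, the graph of $\chi$ is parametrized by a phase function
$$\psi(x,\eta)-\langle\exp_{x'}^{-1}y',\eta'\rangle-y_n\eta_n,\qquad\eta'\in T^*_{x'}\partial X .$$
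This follows from the form of the Jacobian of $\chi$ at the boundary [BCS, §1]. The function $\psi$ is homogeneous of degree one and satisfies the transmission condition. At $x_n=0$ we have $\psi=0$ and $\partial_{x_n}\partial_{\eta_n}\psi>0$.

Conversely, every such $\psi$ defines the germ of an admissible symplectomorphism along the boundary. These functions form a convex set, which contains $x_n\eta_n$. We join $\psi$ to $x_n\eta_n$ linearly and cut off the Hamiltonian of the resulting isotopy by a function of $x_n$. This gives a smooth family of admissible symplectomorphisms $\chi_t$, with $\chi_0=\chi$, such that $\chi_1$ is the identity over a collar.

Let $\mathcal U_t$ be the corresponding operators, with amplitudes depending smoothly on $t$. By the composition theorem of [BCS, §§3, 5], the operators $\mathcal U_t^*\mathcal U_t$ and $\mathcal U_t\mathcal U_t^*$ are elliptic elements of order and type zero in Boutet de Monvel's calculus. Their symbols depend smoothly on $t$, since $t$ enters the estimates like an additional tangential variable. So both families are norm continuous. The index of $\mathcal U_t$ is the difference of the ranks of their spectral projections for a small interval $[0,\delta)$. It is therefore constant in $t$.

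For $\chi_1$, we may choose $u$ to depend only on $y'$ near the boundary, because the cospheres are simply connected. Near the boundary we take $U^{\chi_1}$ to be multiplication by this function. Two copies of $\chi_1$ then define a homogeneous symplectomorphism for the doubles of $Y$ and $X$, and $\mathcal U_1\oplus\mathcal U_1$ is a scalar elliptic FIO associated with it. Theorem 5.1 gives $2\operatorname{ind}\mathcal U_1=0$. ∎

## 7. Appendix: Microlocal Sheaves

Let $M$ be an oriented real analytic manifold of dimension $d$. Sheaves are objects of the stable ∞-category of sheaves of complexes over $k$, and all functors are derived. We write $D^{\ge a}$ and $D^{\le a}$ for complexes with cohomology in the indicated degrees. We put $\omega=k[d]$, $D'=\mathcal Hom(-,k)$ and $D=\mathcal Hom(-,\omega)$.

The microsupport off the zero section is denoted by $SS(F)\subset S^*M$. Its image under $\pi:S^*M\to M$ is the *front*. Constructible sheaves are bounded and have finite-dimensional stalks. When we say that $F$ is simple along $\Lambda$, we include that $SS(F)=\Lambda$.

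**(A1) Local systems.** A local system is a locally constant sheaf, possibly unbounded and of infinite rank. The inclusion of local systems in sheaves has both adjoints. The local system $R_y$ is defined by $\operatorname{Hom}(R_y,\mathcal V)=\mathcal V_y$. Its stalk is $C_*(\Omega M)$, placed in nonpositive degrees. The left adjoint sends $k_y$ to $R_y[d]$.

We call $F$ *reduced* if $\operatorname{Hom}(F,\mathcal V)=0$ for all local systems $\mathcal V$. Equivalently, $\Gamma_c(F\otimes\mathcal V)=0$ for all $\mathcal V$.

If $M$ is simply connected and $\mathcal V\in D^{\le j}$, Poincaré duality gives $\Gamma_c(\mathcal V)\in D^{\le j+d}$ and $H_c^{j+d}(\mathcal V)=H^j(\mathcal V_y)$.

**(A2) Microsheaves** [KS, Chapters IV–VII], [Gu, Part 10], [NS]. Microsheaves form a stack on $S^*M$, with morphism sheaves $\mu hom$. For constructible $F$ there is Sato's triangle
$$D'F\otimes G\to\mathcal Hom(F,G)\to\pi_*\mu hom(F,G).\tag{7.1}$$
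If $F$ is simple along a smooth Legendrian $\Lambda$, then $\mu hom(F,F)=k_\Lambda$. Contact transformations have local quantizations by simple kernels, unique up to shift and isomorphism. These preserve $\mu hom$ and simplicity.

The obstructions to the existence of a simple microsheaf on $\Lambda$ are the Maslov class and a relative Stiefel–Whitney class in $H^2(\Lambda;\{\pm1\})\subset H^2(\Lambda;k^\times)$. They vanish exactly when the stable Gauss map $\Lambda\to U/O$ lifts to the $2$-connected cover. On a connected $\Lambda$, two simple microsheaves differ by a shift and a rank one local system. If $\Lambda$ is subanalytic and $\pi|_\Lambda$ is finite, they are represented locally on $M$ by constructible sheaves with microsupport $\Lambda$.

**(A3) Isotopies** [GKS], [Ku]. The contact flow $\phi_t$ of a Hamiltonian $h$ is quantized by equivalences $T^h_t$ of the category of sheaves, which fix local systems. The family $T^h_tF$ has as its microsupport the *movie* of $\phi_tSS(F)$, on which the covariable of $t$ is $-h$. More generally, take a family of compact Legendrians over a ball. Restriction is then an equivalence from the sheaves microsupported in its movie to those microsupported in any one member.

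If the covariables of the parameters of a family of sheaves are nonpositive on its microsupport, there are natural *continuation morphisms*, functorial for the product order on the parameters. In particular, for $h\ge0$ there are morphisms $F\to T^h_tF$, $t\ge0$. For compactly supported $F$, the complex $\operatorname{Hom}(F,G)$ does not change during an isotopy of $F$ or $G$ in which their microsupports remain disjoint.

**(A4) The Sato–Sabloff triangle** [KL]. Let $T_t$ quantize a Reeb flow $\phi_t$. Suppose that $SS(F)$ and $SS(G)$ are compact analytic Legendrians, and that one of the two sheaves has compact support. For small $\delta>0$ we have $\operatorname{Hom}(F,G)=\operatorname{Hom}(F,T_\delta G)$, and there is a triangle
$$\operatorname{Hom}(T_\delta F,G)\to\operatorname{Hom}(F,G)\to\Gamma\mu hom(F,G).\tag{7.2}$$
If $G$ is constructible with compact support, then (7.1) gives $\operatorname{Hom}(G,F)=\Gamma_c(D'G\otimes T_\delta F)$. Hence
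$$\operatorname{Hom}(G,F)^\vee=\operatorname{Hom}(T_\delta F,G)[d].\tag{7.3}$$

**(A5) Doubling** [Gu], [NS], [KL]. Let $\mathscr L$ be a simple microsheaf on a compact analytic Legendrian $\Lambda$. For small $t$, the fibers of $F\to T_tF$, formed with local representatives $F$ of $\mathscr L$, glue to a compactly supported sheaf $w_{0,t}$. Put $w_{a,b}=T_aw_{0,b-a}$. Its microsupport is $\phi_a\Lambda\sqcup\phi_b\Lambda$, with microsheaves $T_a\mathscr L$ and $T_b\mathscr L[-1]$.

The local formula is functorial. So these sheaves form a family in $(a,b)$, and there are triangles $w_{a,b}\to w_{a,c}\to w_{b,c}$. The continuation morphism $w_{a,b}\to T_{b-a}w_{a,b}$ is zero, since it factors through $w_{b,b}=0$.

**Lemma 7.1.** *Let $SS(G)$ be a compact analytic Legendrian, possibly empty. Then $\operatorname{Hom}(w_{a,b},G)$ is a finite iterated extension of the complexes $\Gamma\mu hom(T_t\mathscr L,G)$ with $a\le t<b$.*

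*Proof.* By analyticity, the times at which $\phi_t\Lambda$ meets $SS(G)$ form a discrete set. After subdividing, we may assume that $[a,b]$ contains no such time, or exactly one, at an endpoint.

In the first case, subdivide further, so that $[a,2b-a]$ contains none. The continuation morphism $w_{a,b}\to T_{b-a}w_{a,b}$ is zero and induces an isomorphism on $\operatorname{Hom}(-,G)$. Hence $\operatorname{Hom}(w_{a,b},G)=0$.

If the only such time is $b$, then $\operatorname{Hom}(w_{a,b},G)=\operatorname{Hom}(T_{-\delta}w_{a,b},G)=0$ by (A4) and the first case. If it is $a$, then $\operatorname{Hom}(T_\delta w_{a,b},G)=0$, and (7.2) gives the assertion. ∎

## References

[BCS] U. Battisti, S. Coriasco and E. Schrohe. Fourier integral operators of Boutet de Monvel type. arXiv:1407.2738.

[BGT] A. Blumberg, D. Gepner and G. Tabuada. A universal characterization of higher algebraic K-theory. *Geom. Topol.* 17, 2013.

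[Bo] A. Borel. Stable real cohomology of arithmetic groups. *Ann. Sci. École Norm. Sup.* 7, 1974.

[CD] B. Calmès, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle. Hermitian K-theory for stable ∞-categories I, II. arXiv:2009.07223, arXiv:2009.07224.

[CFO] K. Cieliebak, U. Frauenfelder and A. Oancea. Rabinowitz Floer homology and symplectic homology. *Ann. Sci. École Norm. Sup.* 43, 2010.

[DGMR] R. J. Deeley, M. Goffeng, A. Masters and E. Rezaei. A family index theorem for contact degree. arXiv:2612.15767.

[DS] J. J. Duistermaat and I. M. Singer. Order-preserving isomorphisms between algebras of pseudo-differential operators. *Comm. Pure Appl. Math.* 29, 1976.

[ElM] Y. Eliashberg and N. Mishachev. *Introduction to the h-Principle*. AMS, 2002.

[EM] C. Epstein and R. Melrose. Contact degree and the index of Fourier integral operators. *Math. Res. Lett.* 5, 1998.

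[Ep] C. Epstein. Subelliptic $\mathrm{Spin}_{\mathbb C}$ Dirac operators III. The Atiyah–Weinstein conjecture. *Ann. of Math.* 168, 2008.

[GGV] S. Ganatra, Y. Gao and S. Venkatesh. Rabinowitz Fukaya categories and the categorical formal punctured neighborhood of infinity. arXiv:2212.14863.

[GKS] S. Guillermou, M. Kashiwara and P. Schapira. Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems. *Duke Math. J.* 161, 2012.

[Gu] S. Guillermou. Sheaves and symplectic geometry of cotangent bundles. *Astérisque* 440, 2023.

[KL] C. Kuo and W. Li. Spherical adjunction and Serre functor from microlocalization. arXiv:2210.06643.

[KS] M. Kashiwara and P. Schapira. *Sheaves on Manifolds*. Springer, 1990.

[Ku] C. Kuo. Wrapped sheaves. arXiv:2102.06791.

[La] O. Lazarev. Contact manifolds with flexible fillings. arXiv:1610.04837.

[LNT] E. Leichtnam, R. Nest and B. Tsygan. Local formula for the index of a Fourier integral operator. *J. Differential Geom.* 59, 2001.

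[Mi] J. Milnor. Infinite cyclic coverings. In *Conference on the Topology of Manifolds*. Prindle, Weber & Schmidt, 1968.

[MM] J. Milnor and J. Moore. On the structure of Hopf algebras. *Ann. of Math.* 81, 1965.

[NS] D. Nadler and V. Shende. Sheaf quantization in Weinstein symplectic manifolds. arXiv:2007.10154.

[Ra] A. Ranicki. *Algebraic L-Theory and Topological Manifolds*. Cambridge University Press, 1992.

[VS] M. Vigué-Poirrier and D. Sullivan. The homology theory of the closed geodesic problem. *J. Differential Geom.* 11, 1976.

[W1] A. Weinstein. Fourier integral operators, quantization, and the spectra of Riemannian manifolds. In *Géométrie symplectique et physique mathématique*. CNRS, 1975.

[W2] A. Weinstein. Some questions about the index of quantized contact transformations. *Sūrikaisekikenkyūsho Kōkyūroku* 1014, 1997.
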